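\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\roman*)}

\newtheorem{satz}{Theorem}[section]
\newtheorem{lem}[satz]{Lemma}
\newtheorem{prop}[satz]{Proposition}
\newtheorem{kor}[satz]{Corollary}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\theoremstyle{definition}
\newtheorem{defn}[satz]{Definition}
\newtheorem{bem}[satz]{Remark}
\newtheorem{Ex}[satz]{Example}
\newtheorem{Const}[satz]{Construction}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Xan}{X^{\mathrm{an}}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}

\title[Garland complexes and tropical manifolds]{Garland complexes for Berkovich spaces and fundamental groups of tropical manifolds}
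\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety with projective semistable reduction over a non-archimedean field.
We show that its Berkovich space is, up to homotopy in any given range of degrees, a high-dimensional expander:
for every $d\geq2$ it is modelled in degrees less than $d$ by a weighted $d$-dimensional simplicial complex
in which the link of a face with $j$ vertices has second eigenvalue at most $1/(j+1)$.
These constants are the thresholds in Garland's vanishing theorem, and they are optimal.
The same holds for polarized tropical manifolds.
We also prove a converse for fundamental groups: a group is the fundamental group of a polarized tropical manifold
if and only if it satisfies \.Zuk's spectral criterion with equality allowed.
The main tool is a P\'olya urn whose initial contents are divisor classes.

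\bigskip

\noindent
MSC: Primary: 14T20; Secondary: 14G22, 05E45, 20F65

\bigskip

\noindent
Keywords: Tropical manifolds, Berkovich spaces, skeleta, high-dimensional expanders, \.Zuk's criterion
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a complete, algebraically closed non-archimedean field $K$.
If $X$ has a strictly semistable model, its Berkovich space $\Xan$ retracts onto a skeleton,
the dual complex of the special fiber \cite{Ber}.
Another polyhedral picture of $X$ is given by a tropicalization.
The best behaved tropicalizations are the smooth ones, which are locally Bergman fans of matroids \cite{IKMZ}.
Spaces with this local structure are called tropical manifolds.

For curves, both pictures are well understood.
Skeleta are graphs, every connected graph occurs up to homotopy,
and Jell proved that a curve of positive genus has a smooth tropicalization exactly when it is a Mumford curve \cite{Jell}.
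The fundamental groups that arise are the free groups of finite rank.

In higher dimension there are constraints; see \cite{Payne} for a survey of the topology of $\Xan$.
Koll\'ar realized every finite simplicial complex as the dual complex of a projective simple normal crossing variety \cite{Kollar},
but Cartwright showed that the dual complex of a semistable degeneration of surfaces is never homeomorphic to a closed hyperbolic surface \cite{Ca2}.

In this paper we ask which condition is satisfied by the homotopy types of Berkovich spaces and tropical manifolds in general,
and which groups are fundamental groups of tropical manifolds.
Both questions lead to the same spectral condition.

We call a weighted pure simplicial complex of dimension $d$ a \emph{Garland complex} if,
for $1\leq j\leq d-1$, the random walk on the link of every face with $j$ vertices has second eigenvalue at most $1/(j+1)$
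(see Definition \ref{defn Garland}).
The strict form of this inequality is the hypothesis of Garland's vanishing theorem for $H^j$ \cite{Garland}.

\begin{theointro}[Theorem \ref{main theorem}] \label{thmA}
Let $X$ be a smooth projective variety with projective semistable reduction, and let $d\geq2$.
Then there are a $d$-dimensional Garland complex $G$ and a continuous map $G\to\Xan$
that induces isomorphisms on $\pi_i$ for all $i<d$.
The same holds with any polarized tropical manifold in place of $\Xan$.
\end{theointro}

There is no condition on the characteristic, and $d$ is independent of $\dim X$.
None of the constants $1/(j+1)$ can be lowered (see Remark \ref{bem sharp}).
A polarization of a tropical manifold is the analogue of an ample line bundle on a model (see Definition \ref{defn polarized}).
Every smooth tropical variety in $\R^N$ is homeomorphic to a polarized one.

For $d=2$ the strict inequality is \.Zuk's criterion for Kazhdan's property (T) \cite{Zuk, BS}.
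We call a group a \emph{\.Zuk group} if it is the fundamental group of a finite complex of triangles
whose links have second eigenvalue at most $1/2$ (see Definition \ref{defn Zuk}).
Since we allow equality, this class contains free groups and $\Z^n$ as well as many Kazhdan groups.
Our second result characterizes the fundamental groups of polarized tropical manifolds.
This is the tropical counterpart of Serre's problem on the fundamental groups of complex projective manifolds.

\begin{theointro}[Theorem \ref{main theorem II}] \label{thmB}
For a group $\pi$ the following are equivalent:
\begin{enumerate}
\item $\pi$ is the fundamental group of a polarized tropical manifold.
\item $\pi$ is the fundamental group of a polarized tropical manifold of dimension two.
\item $\pi$ is a \.Zuk group.
\item For every $d\geq2$, $\pi$ is the fundamental group of a $d$-dimensional Garland complex.
\end{enumerate}
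\end{theointro}

In particular, for $X$ as in Theorem \ref{thmA}, the group $\pi_1(\Xan)$ is a \.Zuk group.
It is therefore the fundamental group of a smooth tropical surface, whether or not $X$ has a smooth tropicalization.
The implication from iii) to iv) is a purely combinatorial statement, but our proof of it passes through tropical geometry.
It also follows that every finitely presented group embeds into the fundamental group of a polarized tropical surface (see Corollary \ref{cor embed}).
On the other hand, the fundamental groups of closed negatively curved manifolds of dimension at least two are not \.Zuk groups
(see Remark \ref{bem negative}).

The surfaces that we construct are abstract tropical manifolds, and we do not claim that they are tropicalizations.
So for Berkovich spaces we obtain a necessary condition, and for tropical manifolds a characterization.

Theorem \ref{thmA} rests on an explicit formula.
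Let $\Xcal$ be a regular projective model whose special fiber $\sum_v m_vZ_v$ has simple normal crossings and a simplicial dual complex $\Delta$.
Write $D_v=m_v[Z_v]$ and let $L$ be an ample class.
For a non-empty multiset $\alpha$ of vertices of $\Delta$ consider the intersection number
\begin{align*}
R(\alpha)=\int_{\Xcal}e^{tL}\prod_v D_v(D_v+1)\cdots(D_v+\alpha_v-1).
\end{align*}
If the $D_v$ were positive numbers, the product would be proportional to the probability
of a given sequence of draws from a P\'olya urn with initial contents $D_v$.
Here they are nilpotent classes with sum zero.

\begin{theointro}[Theorem \ref{urn theorem}] \label{thmC}
Let $\alpha$ be a multiset of size $j\geq1$ whose support is a simplex of $\Delta$, and let $t$ be sufficiently large.
Then $R(\alpha)>0$ and $\sum_aR(\alpha+a)=jR(\alpha)$.
The random walk defined by the matrix $(R(\alpha+a+b))_{a,b}$ has second eigenvalue at most $1/(j+1)$.
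\end{theointro}

On a tropical manifold, the eigenfunctions for the extremal value $1/(j+1)$ are exactly
the local affine functions that vanish at the barycenter of $\alpha$.

Let us describe the closest earlier work.
Cartwright's tropical complexes \cite{Ca1} record the Hodge index theorem through local matrices with one positive eigenvalue.
The diagonal entries of these matrices are extra data, and our weights absorb them into the complex.
Forms with one positive eigenvalue were related to local spectral expansion by Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV},
for matroids and with the bound $0$.
Golowich \cite{Gol}, refining a construction of Liu, Mohanty and Yang \cite{LMY}, built complexes with the bounds $1/(j+1)$ from an arbitrary graph.
For curves our formula essentially gives his weights (see Example \ref{example curves}),
and we use their device of coloring repeated vertices.
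The converse in Theorem \ref{thmB} uses Wilson's cyclotomic method for constructing designs \cite{Wilson, LW}.

We prove Theorem \ref{thmC} in Section \ref{section urn} and Theorem \ref{thmA} in Section \ref{section Garland}.
In Section \ref{section converse} we construct a tropical surface from a \.Zuk group.
The idea is to replace each edge of the complex by many parallel copies and then to complete each link to the incidence graph of a matroid of rank three.
The Bergman fans of these matroids glue only if the number of added lines through each point has one specific value.
The eigenvalue bound $1/2$ is what allows us to reach this value.

\subsection*{Conventions}
Varieties are irreducible.
We say that $X$ has \emph{projective semistable reduction} if it is the base change to $K$ of a projective strictly semistable scheme
over the valuation ring of a complete discretely valued subfield with algebraically closed residue field.
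In residue characteristic zero this holds whenever $X$ is defined over a discretely valued subfield \cite{KKMS}.
Simplicial complexes are finite, and we identify a simplex with its non-empty set of vertices.

%----------------------------------------------------------------------

\section{Preliminaries}

\subsection{Garland complexes and \.Zuk groups}

A \emph{weighted graph} is a symmetric matrix $A$ with non-negative entries and positive row sums $\deg(a)$.
A loop contributes twice its weight to the diagonal.
We write $\lambda_2$ for the second largest eigenvalue, counted with multiplicity, of the random walk $(A_{ab}/\deg(a))_{a,b}$.
Thus $\lambda_2\leq c$ means that
\begin{align} \label{eq Rayleigh}
\sum_{a,b}A_{ab}f_af_b\leq c\sum_a\deg(a)f_a^2\quad\text{whenever}\quad\sum_a\deg(a)f_a=0.
\end{align}

\begin{defn} \label{defn Garland}
Let $G$ be a connected pure simplicial complex of dimension $d\geq2$ with positive rational weights on its facets.
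The weight $w(s)$ of a face $s$ is the sum of the weights of the facets containing it.
If $|s|\leq d-1$, the \emph{link graph} of $s$ is the $1$-skeleton of its link, with weight $w(s\cup\{a,b\})$ on the edge $\{a,b\}$.
We call $G$ a \emph{Garland complex} if this graph has $\lambda_2\leq1/(|s|+1)$ whenever $1\leq|s|\leq d-1$.
\end{defn}

In dimension two we also want to allow presentation complexes of groups.

\begin{defn} \label{defn Zuk}
A \emph{triangle complex} is obtained from a finite connected graph with at least one edge
by attaching finitely many triangles along closed edge paths of length three, such that every edge is used.
Loops, multiple edges, backtracking and repeated triangles are allowed.
The \emph{degree} of an edge is the number of sides of triangles attached to it.
The \emph{link} of a vertex $v$ is the graph whose vertices are the half-edges at $v$ and whose edges are the corners of triangles at $v$.

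A \emph{\.Zuk complex} is a triangle complex all of whose links have $\lambda_2\leq1/2$.
Its fundamental group is a \emph{\.Zuk group}.
We call both \emph{strict} if all links have $\lambda_2<1/2$.
\end{defn}

We may allow positive rational weights on the triangles, since we can clear denominators and repeat triangles without changing the group.
In particular, the fundamental group of a two-dimensional Garland complex is a \.Zuk group.

\subsection{Polarized tropical manifolds}

Let $M$ be a loopless matroid on a set $E$.
For $F\subset E$ let $u_F$ be the image of its indicator vector in $\R^E/\R\one$.
The \emph{Bergman fan} $B(M)$ is the union of the cones spanned by $u_{F_1},\dots,u_{F_k}$,
where $F_1\subsetneq\dots\subsetneq F_k$ are proper non-empty flats.
It carries the sheaf of \emph{integral affine functions}, which are locally restrictions of affine functions with integer slopes.
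The local cone of $B(M)$ at any point is again a Bergman fan \cite{AK}.

A \emph{tropical manifold} of dimension $n$ is a connected Hausdorff space $W$ with a sheaf of functions
that is locally isomorphic to open subsets of Bergman fans of matroids of rank $n+1$.
We do not add points at infinity.
A function is \emph{affine} if it is locally a rational multiple of an integral affine function.

A \emph{triangulation} of $W$ presents $W$ as a gluing, along faces, of finitely many polyhedra defined over $\Q$, called cells.
Each cell is affinely isomorphic to the product of a simplex and an orthant, and its interior embeds into $W$.
We require that in the charts of $W$ the cells are locally embedded by integral affine maps,
and that the germs of cells at each point form a fan.
Different faces of one cell may be identified.

Consider a continuous function near a point $x$ that is affine with rational slopes on each germ of a cell.
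It is \emph{strictly convex} at $x$ if, after subtracting an affine function,
it is zero on the cell containing $x$ in its interior and positive elsewhere near $x$.

\begin{defn} \label{defn polarized}
A \emph{polarization} of $W$ consists of a triangulation, an open cover $(U_i)$,
and strictly convex functions $\varphi_i$ on $U_i$ whose differences $\varphi_i-\varphi_j$ are affine.
\end{defn}

This is a rational form of the K\"ahler condition of Amini and Piquerez \cite{AP}.

\begin{Ex}
Let $W\subset\R^N$ be a connected smooth tropical variety whose polyhedra are defined over $\Q$.
Choose a complete projective simplicial fan in $\R^N\times\R$ in which $\R^N\times\{0\}$ and the closed cone over $W\times\{1\}$ are unions of cones.
Its slice at height one triangulates $W$, and a strictly convex support function gives a polarization.

In general $W$ is a union of faces of an arrangement of hyperplanes $\langle m_i,x\rangle=c_i$ with $m_i\in\Z^N$ and $c_i\in\R$.
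The vectors $(c_i)$ for which the same sign vectors occur form a set defined by rational linear equations and inequalities.
A rational point of this set gives a smooth tropical variety over $\Q$ that is homeomorphic to $W$.
\end{Ex}

\begin{lem} \label{lem subdivision}
A polarized tropical manifold $W$ has a polarization whose bounded cells form a simplicial complex $\Delta$.
This complex is a deformation retract of $W$.
\end{lem}

\begin{proof}
Subdivide the simplex factor of every cell barycentrically.
Let $b_{(1)}\geq b_{(2)}\geq\cdots$ be the barycentric coordinates on that factor in decreasing order, and let $\psi=\sum_i2^{-i}b_{(i)}$.
This is a well-defined function on $W$, and on each old cell it is strictly convex for the subdivision.
The $\varphi_i$ are strictly convex in the directions leaving an old cell.
So the $\varphi_i+\varepsilon\psi$ define a polarization for small rational $\varepsilon>0$.
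After two such subdivisions the bounded cells form a simplicial complex.
Contracting the orthant factors gives the retraction.
\end{proof}

\subsection{Hodge data}

We isolate the properties of strata that we need.

\begin{defn} \label{defn Hodge}
Let $\Delta$ be a connected simplicial complex of dimension at most $n$ with vertex set $V$.
\emph{Hodge data} on $\Delta$ assign to each simplex $\tau$, with $k=n-\dim\tau$,
a finite-dimensional commutative graded $\Q$-algebra $A(\tau)=\bigoplus_{i=0}^kA^i(\tau)$ with $A^0(\tau)=\Q$,
a linear form $\int_\tau$ on it that vanishes in degrees less than $k$,
and classes $L$ and $D_v$ $(v\in V)$ in $A^1(\tau)$.
For $\tau\subset\sigma$ we are given a homomorphism of graded algebras $A(\tau)\to A(\sigma)$ that preserves $L$ and the $D_v$.
We require:
\begin{enumerate}[label=(H\arabic*)]
\item $\sum_vD_v=0$, and $D_v=0$ in $A(\tau)$ if $\tau\cup\{v\}$ is not a simplex.
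\item $\int_\tau D_v\,y=\int_{\tau\cup\{v\}}y$ for $y\in A(\tau)$, if $v\notin\tau$ and $\tau\cup\{v\}$ is a simplex.
\item $\int_\tau L^k>0$. If $k=1$, then $A^1(\tau)=\Q L$.
If $k\geq2$, then $\int_\tau x^2L^{k-2}<0$ for all non-zero $x\in A^1(\tau)$ with $\int_\tau xL^{k-1}=0$.
\end{enumerate}
\end{defn}

\begin{prop} \label{prop algebraic}
If $X$ has projective semistable reduction, then $\Xan$ is homotopy equivalent to a simplicial complex with Hodge data.
\end{prop}

\begin{proof}
By \cite[Theorem 5.2]{Ber}, $\Xan$ deformation retracts onto the dual complex of a strictly semistable model.
Blowing up the strata in order of increasing dimension replaces this complex by its barycentric subdivision $\Delta$, which is simplicial.
We obtain a regular projective model whose special fiber $\sum m_vZ_v$ has simple normal crossings.

For $\tau\in\Delta$ the stratum $Z_\tau=\bigcap_{v\in\tau}Z_v$ is a smooth projective variety of dimension $\dim X-\dim\tau$.
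Let $A(\tau)$ be its ring of rational cycles modulo numerical equivalence, and let $\int_\tau$ be $\prod_{v\in\tau}m_v$ times the degree.
Let $D_v$ be the restriction of $m_v[Z_v]$, and let $L$ be the restriction of an ample class on the model.
Then (H1) holds because the special fiber is a principal divisor,
(H2) holds by transversality, and (H3) is the Hodge index theorem.
\end{proof}

In the tropical case we use the following theorem.
The \emph{Chow ring} of a simplicial fan is its ring of piecewise polynomial functions modulo the ideal generated by the linear functions.

\begin{satz}[{\cite{AHK}, \cite[Definition 1.5, Theorem 1.6]{ADH}}] \label{thm ADH}
Let $\Sigma$ be a simplicial fan whose support is a Bergman fan and which carries a strictly convex function.
Then the Chow ring of the star of every cone of $\Sigma$ satisfies Poincar\'e duality,
and the Hodge--Riemann relations hold for every strictly convex function on that star.
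\end{satz}

\begin{prop} \label{prop tropical}
A polarized tropical manifold is homotopy equivalent to a simplicial complex with Hodge data.
\end{prop}

\begin{proof}
Take $\Delta$ as in Lemma \ref{lem subdivision}.
For $\tau\in\Delta$, the cells containing $\tau$ define a simplicial fan transversal to $\tau$.
It is a star in the fan at any vertex of $\tau$.
Let $A(\tau)$ be its rational Chow ring, with the usual restriction maps to stars.
Then $A^1(\tau)$ is the space of cellwise affine functions near the interior of $\tau$, modulo affine functions.

The polarization defines $L$.
Let $D_v$ be the class of the cellwise affine function that is $1$ at $v$, is $0$ at all other vertices, and is constant along the orthant factors.
These functions have sum $1$, which gives (H1).

For a maximal cell $\sigma\supset\tau$, let $\vol(\sigma)$ be the absolute value of the determinant of its edge vectors at a vertex,
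where unbounded edges contribute their primitive vectors.
Among the barycentric and orthant coordinates of $\sigma$, multiply those that vanish on $\tau$, and extend the product by zero.
This gives a generator $m_{\sigma,\tau}$ of the top degree of $A(\tau)$.
We put $\int_\tau m_{\sigma,\tau}=1/\vol(\sigma)$.
This is well defined, since it is a positive constant multiple of the degree map for the weights $1$.
Multiplication by $D_v$ factors through $A(\tau\cup\{v\})$ and sends $m_{\sigma,\tau\cup\{v\}}$ to $m_{\sigma,\tau}$, which gives (H2).
Finally (H3) is Theorem \ref{thm ADH} in degrees $0$ and $1$.
\end{proof}

%----------------------------------------------------------------------

\section{Urn theorem} \label{section urn}

In this section $\Delta$ is a simplicial complex with Hodge data, and $t$ is a positive rational number.
A multiset of vertices is a vector $\alpha\in\Z_{\geq0}^V$.
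We write $|\alpha|=\sum\alpha_v$, and $\alpha+a$ for the multiset with one more copy of $a$.

\begin{defn}
If the support of $\alpha$ is a simplex $\tau$, we define for $y\in A(\tau)$
\begin{align*}
I_\alpha(y)=\int_\tau y\,e^{tL}\prod_{v\in\tau}\prod_{i=1}^{\alpha_v-1}(D_v+i)
\qquad\text{and}\qquad R(\alpha)=I_\alpha(1).
\end{align*}
For all other non-empty $\alpha$ we put $I_\alpha=0$ and $R(\alpha)=0$.
\end{defn}

In the algebraic case this is the number $R(\alpha)$ from the introduction.

\begin{lem} \label{lem step}
If $\alpha$ has support $\tau\in\Delta$, then $I_{\alpha+a}(y)=I_\alpha((D_a+\alpha_a)y)$ for all $a\in V$ and $y\in A(\tau)$.
\end{lem}

\begin{proof}
For $a\in\tau$ this is immediate from the definition.
For $a\notin\tau$ we have $\alpha_a=0$.
The claim is then (H2) if $\tau\cup\{a\}$ is a simplex, and otherwise both sides vanish by (H1).
\end{proof}

\begin{lem} \label{lem signature}
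Let $\alpha$ have support $\tau\in\Delta$.
For large $t$ we have $R(\alpha)>0$, and the form $(\xi,\eta)\mapsto I_\alpha(\xi\eta)$ on $A^0(\tau)\oplus A^1(\tau)$
is non-degenerate with exactly one positive eigenvalue.
\end{lem}

\begin{proof}
Let $k=n-\dim\tau$, let $\ell=\int_\tau L^k$, and let $u=\prod_{v\in\tau}(\alpha_v-1)!$.
Then $R(\alpha)$ is a polynomial in $t$ with leading term $u\ell t^k/k!$, so it is positive for large $t$.
If $k=0$, then $A^1(\tau)=0$ and we are done.

Let $k\geq1$.
Write an element of $A^0(\tau)\oplus A^1(\tau)$ as $\xi=s/t+rL+x$, where $\int_\tau xL^{k-1}=0$.
In these coordinates,
\begin{align*}
\lim_{t\to\infty}\frac{t^{2-k}}{u}I_\alpha(\xi^2)
=\frac{\ell}{k!}\left(s^2+2ksr+k(k-1)r^2\right)+\frac1{(k-2)!}\int_\tau x^2L^{k-2}.
\end{align*}
For $k=1$ we have $x=0$ and the last term is omitted.
The expression in parentheses equals $(s+kr)^2-kr^2$, and the last term is negative definite by (H3).
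So the limit is non-degenerate with one positive eigenvalue.
This is an open condition on quadratic forms.
\end{proof}

\begin{satz} \label{urn theorem}
Let $\alpha$ have support $\tau\in\Delta$, let $j=|\alpha|$, and let $t$ be sufficiently large.
Let $\Gamma_\alpha$ be the weighted graph on $\{a\in V\mid\tau\cup\{a\}\in\Delta\}$ with matrix $(R(\alpha+a+b))_{a,b}$.
Then:
\begin{enumerate}
\item $R(\alpha)>0$ and $\sum_aR(\alpha+a)=jR(\alpha)$.
\item $\lambda_2(\Gamma_\alpha)\leq1/(j+1)$.
\item The eigenspace for $1/(j+1)$ consists of those $f$ for which $\sum\alpha_af_a=0$ and $\sum f_aD_a=0$ in $A^1(\tau)\otimes\R$.
\end{enumerate}
\end{satz}

\begin{proof}
Take $t$ so large that Lemma \ref{lem signature} applies to all multisets of size at most $j+2$ supported on simplices.
By (H1) we have $\sum_a(D_a+\alpha_a)=j$, so i) follows from Lemma \ref{lem step}.
Applied to $\alpha+a$, it shows that the vertex $a$ of $\Gamma_\alpha$ has degree
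\begin{align*}
\deg(a)=(j+1)R(\alpha+a).
\end{align*}
Using Lemma \ref{lem step} twice, we find
\begin{align} \label{eq two steps}
R(\alpha+a+b)=I_\alpha\big((D_a+\alpha_a)(D_b+\alpha_b)\big)+\delta_{ab}R(\alpha+a).
\end{align}
For a real function $f$ on the vertices of $\Gamma_\alpha$ put $\xi=\sum_af_a(D_a+\alpha_a)$.
Then
\begin{align*}
\sum_a\deg(a)f_a&=(j+1)I_\alpha(\xi),\\
\sum_{a,b}R(\alpha+a+b)f_af_b&=I_\alpha(\xi^2)+\frac1{j+1}\sum_a\deg(a)f_a^2.
\end{align*}
Suppose the first sum vanishes.
Then $\xi$ is orthogonal to $1$ for the form of Lemma \ref{lem signature}.
Since $I_\alpha(1)>0$, we get $I_\alpha(\xi^2)\leq0$, with equality only for $\xi=0$.
By (\ref{eq Rayleigh}) this proves ii), and it shows that every eigenfunction for $1/(j+1)$ has $\xi=0$.
Conversely, if $\xi=0$, then (\ref{eq two steps}) gives $\sum_bR(\alpha+a+b)f_b=\deg(a)f_a/(j+1)$.
The conditions in iii) say that the two homogeneous parts of $\xi$ vanish.
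\end{proof}

\begin{Ex} \label{example curves}
Let $X$ be a curve with a reduced special fiber whose dual graph is simplicial.
For adjacent vertices $v,w$ and $i,j\geq1$ we get
\begin{align*}
R(iv+jw)&=(i-1)!\,(j-1)!,\\
R(jv)&=(j-1)!\Big(t\deg L|_{Z_v}-\operatorname{val}(v)\sum_{l=1}^{j-1}\frac1l\Big).
\end{align*}
For fixed $i+j$, the first numbers are proportional to the weights used in \cite{Gol}.
\end{Ex}

%----------------------------------------------------------------------

\section{Garland complexes from skeleta} \label{section Garland}

We now turn multisets into simplices by coloring their elements, as in \cite{LMY, Gol}.

\begin{Const} \label{construction G}
Let $\Delta$ be a simplicial complex with Hodge data, let $d\geq2$, and put $N=2d+1$.
Let $G$ be the simplicial complex on $V\times\{1,\dots,N\}$ whose faces are the sets
\begin{align*}
s=\{(v_1,c_1),\dots,(v_j,c_j)\},\qquad j\leq d+1,
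\end{align*}
such that the colors $c_i$ are distinct and $\{v_1,\dots,v_j\}$ is a simplex of $\Delta$.
The $v_i$ need not be distinct, and we write $\alpha(s)$ for their multiset.
A face can be enlarged by repeating a vertex with a new color, so $G$ is pure of dimension $d$.
Fix $t$ so large that Theorem \ref{urn theorem} holds for all $\alpha(s)$, and give a facet $s$ the weight $R(\alpha(s))$.
\end{Const}

\begin{lem} \label{lem homotopy}
The complex $G$ is connected, and the projection $G\to\Delta$ induces isomorphisms on $\pi_i$ for $i<d$.
\end{lem}

\begin{proof}
The preimage of a closed simplex $\tau$ is the $d$-skeleton of the join of $N$ copies of the finite set $\tau$.
This join is $(N-2)$-connected, so its $d$-skeleton is $(d-1)$-connected.
In particular $G$ is connected.
A simplicial map with $(d-1)$-connected preimages of all closed simplices induces isomorphisms on $\pi_i$ for $i\leq d-1$ \cite[Theorem 2]{Bj}.
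\end{proof}

\begin{lem} \label{lem Garland}
$G$ is a Garland complex.
\end{lem}

\begin{proof}
We first show that $w(s)=C_jR(\alpha(s))$ for faces with $j$ vertices, where $C_j>0$ depends only on $j$.
This holds for $j=d+1$.
If it holds for $j+1$, then Theorem \ref{urn theorem} i) gives, with $\alpha=\alpha(s)$,
\begin{align*}
(d+1-j)w(s)&=\sum_{x\notin s}w(s\cup\{x\})\\
&=(N-j)C_{j+1}\sum_aR(\alpha+a)=(N-j)\,j\,C_{j+1}R(\alpha).
\end{align*}

Now let $1\leq j\leq d-1$.
Up to the factor $C_{j+2}$, the link graph of $s$ is the tensor product of $\Gamma_\alpha$ and the complete graph on the $N-j$ unused colors.
The walk on the latter has eigenvalue $1$ once, and its other eigenvalues are $-1/(N-j-1)$.
So the spectrum of the link graph consists of the spectrum of $\Gamma_\alpha$
and of numbers of absolute value at most $1/(N-j-1)<1/(j+1)$.
Theorem \ref{urn theorem} ii) finishes the proof.
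\end{proof}

\begin{satz} \label{main theorem}
Let $Y$ be the Berkovich space of a smooth projective variety with projective semistable reduction, or a polarized tropical manifold.
For every $d\geq2$ there are a $d$-dimensional Garland complex $G$ and a continuous map $G\to Y$ that induces isomorphisms on $\pi_i$ for $i<d$.
\end{satz}

\begin{proof}
By Propositions \ref{prop algebraic} and \ref{prop tropical}, $Y$ is homotopy equivalent to a complex with Hodge data.
Apply Construction \ref{construction G} and Lemmas \ref{lem homotopy} and \ref{lem Garland}.
\end{proof}

\begin{bem} \label{bem sharp}
Garland's theorem says that $H^j(G,\R)=0$ if the link graphs of all faces with $j$ vertices have $\lambda_2<1/(j+1)$;
see \cite{Garland, BS}, and \cite{Opp} for weighted complexes.
If $X$ is a product of $d-1$ Tate curves, then $\Xan$ is homotopy equivalent to a real torus of dimension $d-1$.
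Any $G$ as in Theorem \ref{main theorem} then has $H^j(G,\R)\neq0$ for $1\leq j\leq d-1$.
So each of the bounds $1/(j+1)$ is attained, however $G$ is chosen.
\end{bem}

%----------------------------------------------------------------------

\section{Every \.Zuk group comes from a tropical surface} \label{section converse}

Throughout this section, $P$ is a \.Zuk complex.
For a vertex $v$ we denote by $H_v$ the set of half-edges at $v$ and by $A_v$ the matrix of its link.

\subsection{Block sizes}

\begin{lem} \label{lem regular}
Without changing $\pi_1(P)$, we may assume that all edges have the same even degree $2\delta$ and that $|H_v|\geq2$ for all $v$.
\end{lem}

\begin{proof}
Replace each edge of degree $d_0$ by $2d_0$ parallel copies.
Replace each triangle whose sides have degrees $d_1,d_2,d_3$ by all its lifts, each with weight $1/(d_1d_2d_3)$.
Two copies of an edge are homotopic, since they are sides of two triangles whose other sides agree.
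So $\pi_1$ is unchanged.

In the new link, the matrix entry between a copy of $h$ and a copy of $h'$ is $2(A_v)_{hh'}/(\deg(h)\deg(h'))$.
Hence all degrees are $4$, and the walk has the same non-zero eigenvalues as before.
Now clear denominators.
\end{proof}

We assume this from now on.
The next lemma is the only place where the eigenvalue bound is used.
Let $J$ be the matrix all of whose entries are $1$.

\begin{lem} \label{lem vectors}
There are even positive integers $c$ and $r$, and for each vertex $v$ a finite family $\mathcal Z_v$ of vectors in $\Z_{>0}^{H_v}$, such that
\begin{align} \label{eq moments}
\sum_{z\in\mathcal Z_v}z=c\delta\one
\qquad\text{and}\qquad
\sum_{z\in\mathcal Z_v}\big(zz^T-\operatorname{diag}(z)\big)+cA_v=rJ.
\end{align}
\end{lem}

\begin{proof}
The matrix $A_v$ has eigenvalue $2\delta$ on $\one$, and its eigenvalues on $\one^\perp$ are at most $\delta$.
So $\delta(I+J)-A_v$ is positive semidefinite.
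Completing squares, and writing positive rational numbers as sums of four squares, we get
\begin{align*}
\delta(I+J)-A_v=\sum_{i=1}^ky_iy_i^T\qquad\text{with }y_i\in\Q^{H_v}.
\end{align*}
By adding zero vectors we can use the same $k$ for all $v$.
Let $\ell$ be a large common multiple of $k$ and of all denominators of the $y_i$.
Let $\mathcal Z_v$ consist of the $2k$ vectors $(\delta\ell^2/k)\one\pm\ell y_i$, which have positive integer entries.
With $c=2\ell^2$ we have $\sum z=c\delta\one$ and
\begin{align*}
\sum zz^T=\frac{2\delta^2\ell^4}{k}J+c\big(\delta(I+J)-A_v\big).
\end{align*}
This gives (\ref{eq moments}) with $r=2\delta^2\ell^4/k+c\delta$.
\end{proof}

\subsection{Completing links to matroids}

Let $q$ be a large prime with $q\equiv r+1\pmod{2r}$.
Such primes exist by Dirichlet's theorem, since $r$ is even.
The subgroup $C\subset\F_q^\times$ of index $r$ has odd order, so $-1\notin C$.
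Let $\Lambda$ be the group of maps $x\mapsto\gamma x+\beta$ with $\gamma\in C$ and $\beta\in\F_q$.

We use the following standard consequence of Weil's bound for character sums (compare \cite{Wilson}).
For fixed $r$ and $l$, for distinct $a_1,\dots,a_l\in\F_q$, and for cosets $\kappa_1,\dots,\kappa_l$ of $C$, we have uniformly
\begin{align} \label{eq Weil}
\#\{x\in\F_q\mid x-a_i\in\kappa_i\text{ for all }i\}=q/r^l+O(\sqrt q).
\end{align}

\begin{Const} \label{construction design}
For each $v$ and each $z\in\mathcal Z_v$, take a set that has $z_h$ elements with label $h$ for each $h\in H_v$.
We call it a \emph{base block} at $v$.
Take also $c$ copies of each triangle of $P$.
We call them \emph{base triangles} and regard each as the set of its three sides.

A \emph{slot} at $v$ is an ordered pair of distinct elements of a base block at $v$,
or an ordered pair of distinct sides of a base triangle whose common corner is at $v$.
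A slot has a label $(h,h')\in H_v^2$, given by the labels of the two elements or by the two half-edges of the corner.
The second equation in (\ref{eq moments}) says that each label belongs to exactly $r$ slots.

Assign to each slot $(a,b)$ a coset $\kappa(a,b)$ of $C$, such that $\kappa(b,a)=-\kappa(a,b)$
and such that the slots with a given label receive every coset exactly once.
For $h\neq h'$ this is clearly possible.
For $h=h'$ it is possible because reversal of slots and negation of cosets are both involutions without fixed points.

By (\ref{eq Weil}) we can choose, one at a time, coordinates $\xi(a)\in\F_q$ for the elements of every base block and base triangle such that
\begin{align*}
\xi(b)-\xi(a)\in\kappa(a,b)\quad\text{for every slot }(a,b).
\end{align*}
The \emph{shape} of a base triangle with sides $a_1,a_2,a_3$ is $(\xi(a_3)-\xi(a_1))/(\xi(a_2)-\xi(a_1))$.
There is more than one choice for $\xi(a_3)$, so we can arrange that every triangle of $P$ has two copies of different shapes.
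This property does not depend on the order of the sides.

Let $\widetilde P$ be the following triangle complex.
It has the same vertices as $P$, and an edge $\varepsilon_x$ for every edge $\varepsilon$ of $P$ and every $x\in\F_q$.
For each base triangle and each $g\in\Lambda$ it has the lifted triangle in which the side $a$ has index $g\xi(a)$.
The set of half-edges of $\widetilde P$ at $v$ is $E_v=H_v\times\F_q$.

Finally we define subsets of $E_v$ called \emph{blocks}.
These are the sets $H_v\times\{x\}$ for $x\in\F_q$, and the sets
$\{(\operatorname{label}(a),g\xi(a))\mid a\in B\}$ for base blocks $B$ at $v$ and $g\in\Lambda$.
\end{Const}

Put $m=c\delta|C|$.

\begin{lem} \label{lem matroid}
The blocks in $E_v$ and the corners of $\widetilde P$ at $v$, viewed as pairs of half-edges,
are without repetition the lines of a simple matroid $M_v$ of rank three on $E_v$.
Every element of $E_v$ lies in $m+1$ blocks and in $2m$ corners.
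\end{lem}

\begin{proof}
Consider distinct elements $(h,x)$ and $(h',x')$.
If $x=x'$, they lie in $H_v\times\{x\}$ and in no other block or corner,
because the coordinates within a base block or base triangle are distinct.
If $x\neq x'$, there is a unique slot $(a,b)$ with label $(h,h')$ and $x'-x\in\kappa(a,b)$.
There is then a unique $g\in\Lambda$ with $g\xi(a)=x$ and $g\xi(b)=x'$.
So any two elements lie in exactly one block or corner.
There are several blocks, so this defines a simple matroid of rank three.

A given coordinate is moved to $x$ by exactly $|C|$ elements of $\Lambda$.
By (\ref{eq moments}) the base blocks at $v$ have $c\delta$ elements with label $h$,
and the base triangles have $2c\delta$ sides on the edge of $h$.
Together with the block $H_v\times\{x\}$, this gives the two counts.
\end{proof}

\begin{lem} \label{lem pi1}
The projection $\widetilde P\to P$ induces an isomorphism on fundamental groups.
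\end{lem}

\begin{proof}
Every edge and every triangle of $P$ has a lift.
So it suffices to show that all lifts of an edge agree in the fundamental groupoid of $\widetilde P$.

Let $e$ be a side of a triangle of $P$, and orient the sides so that the triangle gives the relation $ab=e$.
Take two copies of it with shapes $\mu\neq\mu'$, and let $\kappa$ and $\kappa'$ be their cosets for the slot $(a,b)$.
In the groupoid we have
\begin{align} \label{eq relations}
a_xb_y=e_{x+\mu(y-x)}\ \text{ if }y-x\in\kappa,\qquad
a_xb_y=e_{x+\mu'(y-x)}\ \text{ if }y-x\in\kappa'.
\end{align}
Fix $\theta\in\kappa'$ and choose $s\neq0$ with $\theta+s\in\kappa$.
Put $x_2=0$ and $y_2=\theta+s$.
By (\ref{eq Weil}) there is $x_1\notin\{0,s,-s\}$ such that $y_2-x_1$ and $y_2-x_1-s$ lie in $\kappa$.
The four elements $x_i$ and $x_i+s$ are distinct.
So there is $y_1$ such that $y_1-x_i$ and $y_1-x_i-s$ lie in $\kappa$ for $i=1,2$.

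Put $x_i'=x_i+\mu s$ and $y_j'=y_j+(\mu-1)s$.
Then $y_j'-x_i'=y_j-x_i-s$, and
\begin{align*}
z_{ij}:=x_i+\mu(y_j-x_i)=x_i'+\mu(y_j'-x_i').
\end{align*}
For $(i,j)\neq(2,2)$, the first relation in (\ref{eq relations}) gives $a_{x_i}b_{y_j}=a_{x_i'}b_{y_j'}$,
that is $a_{x_i'}^{-1}a_{x_i}=b_{y_j'}b_{y_j}^{-1}$.
These three equations imply the one for $(i,j)=(2,2)$.
Since $y_2-x_2\in\kappa$ and $y_2'-x_2'=\theta\in\kappa'$, we obtain
\begin{align*}
e_{z_{22}}=a_{x_2}b_{y_2}=a_{x_2'}b_{y_2'}=e_{z_{22}+(\mu'-\mu)\theta}.
\end{align*}
The relations (\ref{eq relations}) are invariant under translation of all indices.
Hence $e_z=e_{z+(\mu'-\mu)\theta}$ for all $z$.
As $q$ is prime, all $e_z$ are equal.
\end{proof}

\subsection{The tropical surface}

\begin{Const} \label{construction W}
For every vertex $v$ of $\widetilde P$ and every block $p\subset E_v$, attach a ray $\R_{\geq0}$ at $v$.
For every edge of $\widetilde P$, choose a bijection between the $m+1$ blocks containing one of its half-edges
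and the $m+1$ blocks containing the other.
For each matched pair, attach a strip $[0,1]\times\R_{\geq0}$ along the edge and the two rays.
Call the resulting space $W$.
We regard each triangle as the standard lattice triangle and give each strip its standard lattice.
\end{Const}

\begin{prop} \label{prop surface}
$W$ is a polarized tropical manifold of dimension two, and $\pi_1(W)\cong\pi_1(P)$.
\end{prop}

\begin{proof}
The space $W$ deformation retracts onto $\widetilde P$, so the last claim follows from Lemma \ref{lem pi1}.

The fan $B(M_v)$ is the union of the unimodular cones spanned by $u_e$ and $u_p$, where $e$ lies on the line $p$.
If $p=\{e,e'\}$ is a corner, we merge its two cones into the cone spanned by $u_e$ and $u_{e'}$.
By Lemma \ref{lem matroid}, the cones of the resulting fan correspond exactly to the germs of cells of $W$ at $v$.
This gives a chart at $v$.
On the interiors of the two-dimensional cells we use the standard charts.
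Along an edge or a ray we obtain charts by translating from near an endpoint.
We have to check that the two ends of a bounded edge give the same integral affine functions.

Let $e\in E_v$ be one of its half-edges.
There are $3m+1$ germs $\sigma$ of two-dimensional cells along the edge, namely $2m$ triangles and $m+1$ strips.
Let $u_\sigma$ be the primitive vector of the other side of $\sigma$ at this end.
In the chart at $v$ it is $u_{e'}$ for a corner $\{e,e'\}$, and $u_p$ for a block $p$.
The lines through $e$ partition $E_v\setminus\{e\}$, and $u_{E_v}=0$.
Hence
\begin{align*}
\sum_\sigma u_\sigma=m\,u_e.
\end{align*}
The partition also shows that this is the only relation among $u_e$ and the $u_\sigma$, and that they span a saturated lattice.

Let $F$ be a cellwise affine function near an interior point of the edge, with slope $a$ along $u_e$ and slopes $b_\sigma$ along the $u_\sigma$.
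We call $\sum b_\sigma-ma$ its \emph{defect}.
For the chart at $v$, the function $F$ is integral affine if and only if its slopes are integers and its defect is zero.
Seen from the other end of the edge, $a$ becomes $-a$.
The slope $b_\sigma$ becomes $b_\sigma-a$ for the $2m$ triangles, and it is unchanged for the strips.
So the defect becomes
\begin{align*}
\sum b_\sigma-2ma+ma=\sum b_\sigma-ma.
\end{align*}
It is the same at both ends, so $W$ is a tropical manifold.

For the polarization, fix an integer $T$ larger than $m+1$ and than all $|E_v|$.
Define a conewise linear function $\varphi_v$ near $v$ by
\begin{align*}
\varphi_v(u_e)=\frac{T}{|E_v|}\quad\text{for }e\in E_v,\qquad
\varphi_v(u_p)=\frac{T|p|}{|E_v|}-1\quad\text{for blocks }p.
\end{align*}
All these values are positive, so $\varphi_v$ is strictly convex at $v$.
Along the ray of a block $p$ the only relation is $\sum_{e\in p}u_e=u_p$, and we have $\sum_{e\in p}\varphi_v(u_e)-\varphi_v(u_p)=1$.
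Along a bounded edge the defect of $\varphi_v$ is $T-(m+1)>0$.
In both cases we can subtract an affine function so that the slope along the edge is zero and all transversal slopes are positive.
So $\varphi_v$ is strictly convex along edges and rays.

The defect $T-(m+1)$ does not depend on $v$.
Hence the functions obtained from the two ends of an edge differ by an affine function.
We use the $\varphi_v$ near the vertices, their extensions on thin neighborhoods of the open edges and rays,
and $0$ on the open two-dimensional cells.
This is a polarization.
\end{proof}

\begin{satz} \label{main theorem II}
The four conditions of Theorem \ref{thmB} are equivalent.
They hold for $\pi_1(\Xan)$ whenever $X$ is a smooth projective variety with projective semistable reduction.
\end{satz}

\begin{proof}
Theorem \ref{main theorem} shows that i) implies iv) and that $\pi_1(\Xan)$ satisfies iv).
The case $d=2$ of iv) gives iii).
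Proposition \ref{prop surface} shows that iii) implies ii), and ii) is a special case of i).
\end{proof}

\subsection{Examples}

\begin{kor} \label{cor embed}
Every finitely presented quotient of a strict \.Zuk group is the fundamental group of a polarized tropical surface.
Every finitely presented group embeds into the fundamental group of such a surface.
\end{kor}

\begin{proof}
A link has $\lambda_2<1/2$ if and only if $Q_v=A_v-\frac12\operatorname{diag}(\deg)$ is non-degenerate with exactly one positive eigenvalue.
This persists if we attach a triangle of small weight $\varepsilon$ along existing edges.
It also persists if the triangle has two existing sides and one new side.
Indeed, the new half-edges contribute a diagonal block $-\frac\varepsilon2I$, whose Schur complement is $Q_v+O(\varepsilon)$.
Any closed edge path can be made null-homotopic by finitely many such steps, without imposing other relations.
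So finitely presented quotients of strict \.Zuk groups are strict \.Zuk groups, and Theorem \ref{main theorem II} gives the first claim.

Random groups in the triangular model at density strictly between $1/3$ and $1/2$ are, with high probability,
non-elementary hyperbolic strict \.Zuk groups \cite{Zuk, KK}.
Fix such a group $\pi$.
Every finitely presented group $H$ embeds into a quotient of $\pi$ \cite{Ols}.
Lift the generators of $H$ to $\pi$ and impose on them the finitely many relations of $H$.
The embedding factors through the resulting finitely presented quotient, which therefore contains $H$.
\end{proof}

\begin{bem} \label{bem negative}
The class of \.Zuk groups is nevertheless restricted, as the Bochner argument of Wang \cite{Wang} and Izeki--Nayatani \cite{IN} shows.
Let $f$ be a map from a \.Zuk complex $P$ to a closed manifold of negative sectional curvature.
Choose $f$ in its homotopy class so that the edges are geodesic and $\mathcal E=\sum_\varepsilon\deg(\varepsilon)\operatorname{length}(f\varepsilon)^2$ is minimal.
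The initial velocities $F(h)$ of the half-edges at $v$ then satisfy $\sum\deg(h)F(h)=0$, so (\ref{eq Rayleigh}) gives
\begin{align*}
\sum_{\text{corners }\{h,h'\}\text{ at }v}|F(h)-F(h')|^2\geq\frac12\sum_{h\in H_v}\deg(h)|F(h)|^2.
\end{align*}
Summed over $v$, the right side is $\mathcal E$, and the left side is at most $\mathcal E$ by triangle comparison.
So equality holds at every corner, and every triangle is degenerate in the universal cover.
Hence $f$ factors up to homotopy through a finite graph, and $f_*$ factors through a free group.
In particular, the fundamental group of such a manifold of dimension at least two is not a \.Zuk group.
\end{bem}

\begin{thebibliography}{KKMS73}

\bibitem[AHK18]{AHK} K.~Adiprasito, J.~Huh and E.~Katz. Hodge theory for combinatorial geometries. \emph{Ann. of Math.} 188, 2018.

\bibitem[AP20]{AP} O.~Amini and M.~Piquerez. Hodge theory for tropical varieties. arXiv:2007.07826.

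\bibitem[ALOV19]{ALOV} N.~Anari, K.~Liu, S.~Oveis Gharan and C.~Vinzant. Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid. \emph{Proc. STOC}, 2019.

\bibitem[ADH23]{ADH} F.~Ardila, G.~Denham and J.~Huh. Lagrangian geometry of matroids. \emph{J. Amer. Math. Soc.} 36, 2023.

\bibitem[AK06]{AK} F.~Ardila and C.~Klivans. The Bergman complex of a matroid and phylogenetic trees. \emph{J. Combin. Theory Ser. B} 96, 2006.

\bibitem[B\'S97]{BS} W.~Ballmann and J.~\'Swi\k{a}tkowski. On $L^2$-cohomology and property (T) for automorphism groups of polyhedral cell complexes. \emph{Geom. Funct. Anal.} 7, 1997.

\bibitem[Ber99]{Ber} V.~Berkovich. Smooth $p$-adic analytic spaces are locally contractible. \emph{Invent. Math.} 137, 1999.

\bibitem[Bj\"o03]{Bj} A.~Bj\"orner. Nerves, fibers and homotopy groups. \emph{J. Combin. Theory Ser. A} 102, 2003.

\bibitem[Car13]{Ca1} D.~Cartwright. Tropical complexes. arXiv:1308.3813.

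\bibitem[Car15]{Ca2} D.~Cartwright. Excluded homeomorphism types for dual complexes of surfaces. arXiv:1506.04712.

\bibitem[Gar73]{Garland} H.~Garland. $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups. \emph{Ann. of Math.} 97, 1973.

\bibitem[Gol21]{Gol} L.~Golowich. Improved product-based high-dimensional expanders. arXiv:2105.09358.

\bibitem[IKMZ19]{IKMZ} I.~Itenberg, L.~Katzarkov, G.~Mikhalkin and I.~Zharkov. Tropical homology. \emph{Math. Ann.} 374, 2019.

\bibitem[IN05]{IN} H.~Izeki and S.~Nayatani. Combinatorial harmonic maps and discrete-group actions on Hadamard spaces. \emph{Geom. Dedicata} 114, 2005.

\bibitem[Jel18]{Jell} P.~Jell. Constructing smooth and fully faithful tropicalizations for Mumford curves. arXiv:1805.11594.

\bibitem[KKMS73]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat. \emph{Toroidal embeddings I}. Lecture Notes in Math. 339, Springer, 1973.

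\bibitem[Kol14]{Kollar} J.~Koll\'ar. Simple normal crossing varieties with prescribed dual complex. \emph{Algebr. Geom.} 1, 2014.

\bibitem[KK13]{KK} M.~Kotowski and M.~Kotowski. Random groups and property (T): \.Zuk's theorem revisited. \emph{J. Lond. Math. Soc.} 88, 2013.

\bibitem[LW00]{LW} E.~Lamken and R.~Wilson. Decompositions of edge-colored complete graphs. \emph{J. Combin. Theory Ser. A} 89, 2000.

\bibitem[LMY20]{LMY} S.~Liu, S.~Mohanty and E.~Yang. High-dimensional expanders from expanders. \emph{Proc. ITCS}, 2020.

\bibitem[Ols95]{Ols} A.~Yu. Olshanskii. The SQ-universality of hyperbolic groups. \emph{Sb. Math.} 186, 1995.

\bibitem[Opp18]{Opp} I.~Oppenheim. Local spectral expansion approach to high dimensional expanders part I: descent of spectral gaps. \emph{Discrete Comput. Geom.} 59, 2018.

\bibitem[Pay15]{Payne} S.~Payne. Topology of nonarchimedean analytic spaces and relations to complex algebraic geometry. \emph{Bull. Amer. Math. Soc.} 52, 2015.

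\bibitem[Wan98]{Wang} M.-T. Wang. A fixed point theorem of discrete group actions on Riemannian manifolds. \emph{J. Differential Geom.} 50, 1998.

\bibitem[Wil72]{Wilson} R.~Wilson. Cyclotomy and difference families in elementary abelian groups. \emph{J. Number Theory} 4, 1972.

\bibitem[\.Zuk03]{Zuk} A.~\.Zuk. Property (T) and Kazhdan constants for discrete groups. \emph{Geom. Funct. Anal.} 13, 2003.

\end{thebibliography}

\end{document}
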